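\documentclass[12pt,leqno]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\Gamma}
\newcommand{\back}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Uni}{\operatorname{U}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
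\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sn}{\operatorname{sn}}

\begin{document}

\title[Non-geodesic homology of hyperbolic manifolds]
{Non-Geodesic Homology below the Middle Dimension for Congruence Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Since the work of Millson \cite{M} and Millson-Raghunathan \cite{MiR}, totally geodesic submanifolds have been the main geometric source of homology in arithmetic hyperbolic manifolds. Kudla and Millson \cite{KM} tied them to theta series. Bergeron, Millson and Moeglin \cite{BMM} then proved an analogue of the Hodge conjecture: for a closed congruence hyperbolic $n$-manifold of simple type, totally geodesic submanifolds span the $k$-th rational homology when $k>2n/3$.

In this paper we consider the same question below the middle dimension. One might expect a positive answer there. It is positive for $k=1$, and exactly for $k<n/2$ a second family of totally geodesic submanifolds appears, which is not covered by the theory of Kudla-Millson. We show that the answer is nevertheless negative for $(4n+2)/9\le k<n/2$, in every commensurability class.

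\subsubsection*{Geodesic cycles}

We first describe the two families. Let $F\ne\Q$ be a totally real field, and let $V$ be a quadratic space over $F$ which has signature $(n,1)$ at one real place and is positive definite at the others. A torsion-free congruence subgroup $\G$ of $\SO(V)\cap\SO_0(n,1)$ defines a closed hyperbolic $n$-manifold $M$. By a {\bf geodesic $k$-cycle} we mean a closed, connected, oriented $k$-manifold with a totally geodesic immersion into $M$.

A subspace $W\subset V$ of signature $(k,1)$ gives rise to a geodesic $k$-cycle. These are the {\it special} cycles of \cite{KM}. If $F'$ is a totally real extension of $F$, one can also take for $W$ a quadratic space of dimension $k+1$ over $F'$ whose restriction of scalars embeds into $V$. This requires $[F':F](k+1)\le n+1$. Cycles of this second kind were studied by Belolipetsky, Bogachev, Kolpakov and Slavich \cite{BBKS}.

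\subsubsection*{The main result}

\begin{theorem}\label{intro-main} (Theorem~\ref{main})
Let $n$ and $k$ be integers with
\[
\frac{4n+2}{9}\le k<\frac n2 .
\]
For every $V$ as above there are a congruence quotient $M$ and a non-zero harmonic $k$-form on $M$ whose integral over every geodesic $k$-cycle vanishes. Hence for $M$, and for every finite cover of $M$, the geodesic $k$-cycles do not span the $k$-th rational homology.
\end{theorem}

The first case is $(n,k)=(13,6)$, and a suitable $k$ exists for all odd $n\ge13$ and all even $n\ge 22$. We do not know whether the constant $4/9$ is optimal.

The harmonic form belongs to a non-tempered automorphic representation $\Pi$ of $\Orth(V)$ built from two Hilbert modular forms $\tau_1,\tau_2$ with complex multiplication. Its periods vanish for two different reasons. The periods over special cycles are Fourier coefficients of theta lifts of the quadratic twists of $\Pi$. We arrange that the {\it global} root numbers of $\tau_1$ and $\tau_2$ are opposite after every quadratic twist, and this forces all these lifts to vanish. For the cycles of the second kind we have no formula in terms of $L$-values. They are defined over infinitely many fields $F'$, and we rule them all out by one condition at a single finite place.

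\subsubsection*{Orthogonal periods at a finite place}

This local statement is the main new ingredient. Let $V$ now be a split quadratic space over a $p$-adic field, and let $I$ be the representation of $\SO(V)$ parabolically induced from a unitary character $\prod_i\mu_i\circ\det$ of a Levi subgroup $\GL_{b_1}\times\dots\times\GL_{b_t}\times\SO(V_0)$. We show

\begin{theorem}\label{intro-local} (Theorem~\ref{local})
Suppose $V=\Res W\oplus U$ for a quadratic module $W$ over a quadratic \'etale algebra, and put $u=\dim U$. Assume that $b_1,b_2>2u$ and $b_1+b_2\ge 4u+5$. If the $\mu_i$ are in general position and $\mu_1(-1)\ne\mu_2(-1)$, then $I$ has no non-zero $\Spin(W)$-invariant functional.
\end{theorem}

In general $\Spin(W)$ has infinitely many orbits on the flag variety. We prove that the stabilizer of each flag contains either a split torus or many reflections. The loss of $2u$ in the count of these reflections is the source of the constant $4/9$.

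\subsubsection*{Relation to earlier work}

In \cite{BMM} it is conjectured that special cycles fail to span in the range $n/2\le k\le 2n/3$, and a counterexample is given for surfaces in Bianchi manifolds. In that range every geodesic cycle is special. The range $k<n/2$ is not treated there.

That a root number can force a theta lift to vanish goes back to Waldspurger \cite{W}. Blasius and Rogawski \cite{BR} found Tate classes on Picard modular surfaces which are not accounted for by modular curves. The role of the signs $\mu_i(-1)$ in Theorem~\ref{intro-local} is modeled on Jacquet's study \cite{J} of the representations of $\GL_r$ distinguished by an orthogonal group.

\subsubsection*{The endoscopic classification}

We use Arthur's classification \cite{A} to construct $\Pi$, and once more in Proposition~\ref{special}. Theorem~\ref{intro-main} therefore rests on the same foundations as \cite{A}, for which see \cite{AGIKMS}; these include the twisted weighted fundamental lemma. The same is true for the theorem of \cite{BMM}. Theorem~\ref{intro-local} does not depend on the classification.

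\section{The hyperbolic manifolds and their geodesic cycles}

Throughout we fix $n$ and $k$ as in Theorem~\ref{intro-main}, and we put
\[
c=n-2k,\qquad s_0=\frac{c+1}{2}.
\]
The hypothesis then reads $c\ge1$ and $k\ge 4c+2$.

\subsection{The orthogonal group and its characters}

We write $(\,,\,)$ for the bilinear form on $V$ and $v_0$ for the real place at which it is indefinite. Note that $V$ is anisotropic. We let $G=\Orth(V)$ and $G_0=\SO(V)$. We write $\A$ for the adeles of $F$ and $[H]=H(F)\back H(\A)$ for a group $H$ over $F$.

We realize hyperbolic $n$-space as the space $D$ of negative lines in $V_{v_0}$. We let $K\simeq\Orth(n)\times\Orth(1)$ be the stabilizer of a base point and $\p$ the tangent space at that point.

Let $\sn$ be the spinor norm. By a {\it quadratic} character we mean one of order at most $2$. For a quadratic character $\eta$ of $F^\times\back\A^\times$ and a finite set $T$ of places of even cardinality we obtain the character
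\begin{equation}\label{xi}
\xi=(\eta\circ\sn)\prod_{v\in T}{\det}_v
\end{equation}
of $G(\A)$, which is trivial on $G(F)$. Every character of the component group of $G(F\otimes\R)$ is the restriction of such a $\xi$.

\subsection{Harmonic forms}\label{harmonic}

Since $k<n/2$, the group $\SO_0(n,1)$ has a unique irreducible unitary representation with cohomology in degree $k$, see \cite{BW}, VI.4. We let $\pi_k$ be its extension to $\Orth(n,1)$ which contains the $K$-type $\wedge^k\p$. The other irreducible representations of $\Orth(n,1)$ lying over it are the twists of $\pi_k$ by characters.

\begin{definition}
An irreducible automorphic representation $\Pi$ of $G(\A)$ has {\it degree $k$} if $\Pi_{v_0}\simeq\pi_k$ and $\Pi_v$ is trivial at the other real places.
\end{definition}

For such a $\Pi$, a vector $f$ in the finite part $\Pi_f$ gives rise to a function $\alpha_f:[G]\to\wedge^k\p^*\otimes\C$ with components in $\Pi$. For each $h\in G(\A)$, the function $x\mapsto\alpha_f(hx)$ on $G(F_{v_0})$ is a closed and coclosed $k$-form on $D$. For $h=1$ it descends to a harmonic form, again denoted $\alpha_f$, on $M=\G\back D$ for any torsion-free congruence subgroup $\G\subset G_0(F)\cap\SO_0(n,1)$ which fixes $f$. If $f\ne0$, then after translating $f$ we may assume that this form is not zero.

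\subsection{The two kinds of geodesic cycles}

The following is a case of the classification in \cite{BBKS}. We include the short proof.

\begin{lemma}\label{classification}
Let $N$ be a geodesic $k$-cycle in $M$, and let $V_1\subset V_{v_0}$ be the subspace of signature $(k,1)$ spanned by a lift of $N$ to $D$. Then there is an orthogonal decomposition $V=W\oplus U$ over $F$ of one of the following kinds.
\begin{enumerate}
\item[(i)] $W_{v_0}=V_1$.
\item[(ii)] $\dim U=c-1$, and $W$ has a self-adjoint endomorphism $J$ whose square is a non-square $\delta\in F^\times$, such that $V_1$ is an eigenspace of $J$ on $W_{v_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stabilizer $\Lambda$ of $V_1$ in $\G$ acts on $V_1$ through a cocompact lattice in $\Orth(k,1)$, hence absolutely irreducibly and with unbounded image. It acts on $V_1^\perp$ with bounded image. Therefore $V\otimes_{F,v_0}\C$ is a semisimple $\Lambda$-module, and $V_1\otimes\C$ is one of its isotypic components. The conjugates of $V_1\otimes\C$ under $\Aut(\C/F)$ are again non-degenerate isotypic components, so distinct conjugates are orthogonal. Since $3(k+1)>n+1$, there are at most two of them.

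If there is one, we are in case (i). If there are two, they are defined over a quadratic extension $F(\sqrt\delta)$. Let $p_1,p_2$ be the orthogonal projections onto them. Then $J=\sqrt\delta\,(p_1-p_2)$ is defined over $F$, and we let $W$ be its image and $U$ its kernel.
\end{proof}

We call $N$ {\it special} in case (i) and {\it quadratic} in case (ii). In case (i) we put $\tilde H=\Spin(W)$. In case (ii), $W$ is a vector space of dimension $k+1$ over $F'=F(\sqrt\delta)$, where $\sqrt\delta$ acts by $J$. It carries the $F'$-bilinear form
\begin{equation}\label{form}
\langle x,y\rangle=(x,y)+\frac{(Jx,y)}{\sqrt\delta},
\end{equation}
and we put $\tilde H=\Res_{F'/F}\Spin(W,\langle\,,\,\rangle)$. In both cases $\tilde H$ maps to $G_0$, acting trivially on $U$. The group $\tilde H(F\otimes\R)$ is the product of $\Spin(k,1)$ with a compact group which acts trivially on $V_1$.

\begin{lemma}\label{period}
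Take the base point of $D$ on the lift of $N$, and let $e\in\wedge^k\p$ be the unit $k$-vector tangent to this lift. Put $\phi(x)=\alpha_f(x)(e)$, so that $\phi\in\Pi$. Then $\int_N\alpha_f$ is a non-zero multiple of $\int_{[\tilde H]}\phi(h)\,dh$.
\end{lemma}

\begin{proof}
Let $K'$ be a small compact open subgroup of $\tilde H(\A_f)$ and $\Lambda'=\tilde H(F)\cap K'$. By strong approximation we have $[\tilde H]/K'=\Lambda'\back\tilde H(F\otimes\R)$. This space fibers over the quotient by $\Lambda'$ of the lift of $N$, which has a finite cover in common with $N$. On it $\phi$ is the pullback of the density of $\alpha_f$ with respect to the volume form of $N$.
\end{proof}

\section{The automorphic representation}\label{construction}

\subsection{Auxiliary choices}

We define positive integers $b_1,b_2$ by
\[
b_2\in\{2c,2c+1\},\qquad b_2\equiv c+1 \pmod 2,\qquad b_1+b_2=2\lfloor k/2\rfloor .
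\]
If $k$ is even we put $t=2$. If $k$ is odd we put $t=3$ and $b_3=1$. Then $b_1+\dots+b_t=k$, and
\begin{equation}\label{b}
b_1,b_2\ge 2c,\qquad b_1+b_2\ge 4c+2,\qquad b_1\equiv b_2\equiv c+1\pmod 2 .
\end{equation}
For odd $n$ we have $b_1>b_2$. We also set
\[
\kappa_i=c+2(b_1+\dots+b_{i-1})+b_i .
\]
Thus $\kappa_1$ and $\kappa_2$ are odd, and $\kappa_3=n-1$.

For odd $n$ we let $\chi$ be the discriminant character of $V$. Its sign at $v_0$ differs from its sign at the other real places, so $\chi\neq1$.

We fix a finite place $w$ of odd residue characteristic at which $G_0$ is split. We also fix a non-empty finite set $\Sigma$ of finite places, not containing $w$, which contains all finite places at which $G_0$ is not quasi-split. For odd $n$ we require that $\Sigma$ contain a place with $\chi_v=1$ and a place with $\chi_v\ne1$. Finally we fix a CM extension $E/F$ which is split at $w$ and inert at all places of $\Sigma$, together with a CM type. We write $\omega$ for the quadratic character of $E/F$.

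\begin{definition}\label{opposed}
Unitary characters $\mu_1,\dots,\mu_t$ of $F_w^\times$ are {\it in general position} if $\mu_1^4$, $\mu_2^4$, $(\mu_1\mu_2)^2$ and $(\mu_1\mu_2^{-1})^2$ are ramified and $\mu_i$ is unramified for $i\ge3$.
\end{definition}

This is a condition on the restrictions to $\calO_w^\times$. It holds if $\mu_1$ and $\mu_2$ have different conductor exponents, both at least $2$, and the other $\mu_i$ are unramified. In particular it is compatible with any values of $\mu_1(-1)$ and $\mu_2(-1)$.

\subsection{Hecke characters and their root numbers}

\begin{lemma}\label{hecke}
There are unitary Hecke characters $\theta_1,\dots,\theta_t$ of $E$, with $\theta_i|_{\A^\times}=\omega^{\kappa_i}$, which have the following properties.
\begin{enumerate}
\item[(i)] At each archimedean place, $\theta_i(z)=(z/|z|)^{\kappa_i}$.
\item[(ii)] For $v\in\Sigma$, the conductor exponents $a_{i,v}$ of the $\theta_{i,v}$ are distinct and exceed that of every quadratic character of $E_v^\times$. The sum $\sum_{v\in\Sigma}(a_{1,v}+a_{2,v})$ is odd.
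\item[(iii)] At every other finite place which does not split in $E$, we have $\theta_{1,v}=\theta_{2,v}$.
\item[(iv)] $\theta_{i,w}=(\mu_i,\mu_i^{-1})$, where the $\mu_i$ are in general position and $\mu_1(-1)\ne\mu_2(-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_0$ be a unitary Hecke character extending $\omega$, and let $e_i\in\{0,1\}$ have the parity of $\kappa_i$. We look for $\theta_i(z)=\theta_0(z)^{e_i}\nu_i(z/\bar z)$, where $\nu_i$ is a character of $[E^1]$ and $E^1$ is the norm one torus. By Hilbert's Theorem~90, the conditions are met by prescribing the $\nu_i$ on the compact group
\[
\calO_w^\times\times\prod_{v\text{ non-split}}E^1(F_v),
\]
trivially on the factors in (iii). This group meets $E^1(F)$ trivially, since it has no component at the other split places. Hence it is a closed subgroup of $[E^1]$, and its characters extend.
\end{proof}

We let $\tau_i$ be the automorphic induction of $\theta_i$ to $\GL_2(\A)$. It is cuspidal, tempered and self-dual. It is symplectic if $\kappa_i$ is odd, and orthogonal with central character $\omega$ if $\kappa_i$ is even. For $v\in\Sigma$ the $\tau_{i,v}$ are supercuspidal and pairwise distinct.

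\begin{lemma}\label{rootnumber}
For every quadratic character $\eta$ of $F^\times\back\A^\times$ we have
\[
\eps(\tfrac12,\tau_1\otimes\eta)=-\eps(\tfrac12,\tau_2\otimes\eta).
\]
In particular, $L(\tfrac12,\tau_1\otimes\eta)\,L(\tfrac12,\tau_2\otimes\eta)=0$.
\end{lemma}

\begin{proof}
The two signs are the root numbers of the characters $\theta_i'=\theta_i\cdot(\eta\circ N_{E/F})$, which again restrict to $\omega$. We compute them with an additive character of $\A_E/E$ which is trivial on $\A$. Then the local root number is $1$ at a split place. By \cite{GGP}, \S\S2--3, the root number of $(z/|z|)^\kappa$ for odd $\kappa$ only depends on the sign of $\kappa$. By the same reference, at an inert place the root number of a character with conductor exponent $a$ which extends $\omega_v$ is $(-1)^a$ times a sign depending only on the additive character.

Hence the local factors of $\theta_1'$ and $\theta'_2$ agree outside $\Sigma$, by (i) and (iii). For $v\in\Sigma$ the twist does not change the conductors, and the ratio of the local factors is $(-1)^{a_{1,v}+a_{2,v}}$.
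\end{proof}

\subsection{The parameter}

As usual we write $\tau[b]$ for the product of $\tau$ with the $b$-dimensional irreducible representation of Arthur's $\SL_2$. We put $\chi'=\chi\omega^k$ for odd $n$, and we define
\begin{equation}\label{psi}
\psi=\begin{cases}
1[c]\boxplus\tau_1[b_1]\boxplus\dots\boxplus\tau_t[b_t]&\text{if $n$ is even},\\
1[c]\boxplus\tau_1[b_1]\boxplus\dots\boxplus\tau_t[b_t]\boxplus\chi'[1]&\text{if $n$ is odd}.
\end{cases}
\end{equation}
For even $n$ all summands are symplectic and the total dimension is $n$. For odd $n$ all summands are orthogonal, the total dimension is $n+1$, and the determinant is $\chi$. The signs at the real places show that $\chi'\ne1$, so the summands are distinct. Thus $\psi$ is a discrete parameter for the quasi-split inner form of $G_0$.

Let $P\subset G_0(F_w)$ be the stabilizer of an isotropic flag $X_1\subset\dots\subset X_t$ with successive quotients of dimensions $b_1,\dots,b_t$. We let $I$ be the representation of $G_0(F_w)$ obtained by normalized induction from the character
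\begin{equation}\label{mu}
\mu(h)=\prod_{i=1}^t\mu_i\bigl(\det(h\,|\,X_i/X_{i-1})\bigr)
\end{equation}
of $P$. It is unitary and of finite length.

\begin{proposition}\label{existence}
There is an automorphic representation $\Pi$ of $G(\A)$ of degree $k$ with the following properties.
\begin{enumerate}
\item[(i)] At almost all places, its Satake parameters are those of a fixed quadratic twist of $\psi$.
\item[(ii)] Up to a quadratic character, the restriction of $\Pi_w$ to $G_0(F_w)$ is a sum of constituents of $I$.
\item[(iii)] For every finite place $v$, no character of $\GL_1$ in the cuspidal support of $\Pi_v$ has absolute value $|\cdot|^{\pm s_0}$.
\end{enumerate}
\end{proposition}

We postpone the proof to Section~\ref{traceformula}. Note that all three properties are preserved under twisting by the characters \eqref{xi}.

\section{The quadratic cycles}

\subsection{The local theorem}

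In this section we work over $F_w$, and except in the last subsection we drop $w$ from the notation. Let $V=W\oplus U$ be an orthogonal decomposition, and put $u=\dim U$. Let $J$ be a self-adjoint endomorphism of $W$ with $J^2=\delta\in F^\times$, such that $W$ is free over $F'=F[T]/(T^2-\delta)$. We allow $\delta$ to be a square.

We let $H$ be the group of elements of $\SO(V)$ which are trivial on $U$ and commute with $J$ on $W$. They are isometries of the form \eqref{form}. We let $H'\subset H$ be the image of the spin group of that form. It is the common kernel of the determinant and the spinor norm over $F'$. Hence $H/H'$ is a finite abelian group of exponent $2$.

\begin{theorem}\label{local}
Assume that $b_1,b_2>2u$ and $b_1+b_2\ge4u+5$. Assume that the $\mu_i$ are in general position and $\mu_1(-1)\ne\mu_2(-1)$. Then $I$ has no non-zero $H'$-invariant functional.
\end{theorem}

Let $\xi$ be a character of $H/H'$. We say that an isotropic flag $X_1\subset\dots\subset X_t$ of type $(b_1,\dots,b_t)$ is {\it relevant} for $\xi$ if the character \eqref{mu} of this flag agrees with $\xi$ on every compact subgroup of its stabilizer in $H$.

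\begin{lemma}\label{localization}
If $I$ has a non-zero $(H,\xi)$-equivariant functional, then some flag is relevant for $\xi$.
\end{lemma}

\begin{proof}
The space $I$ consists of the smooth sections of a line bundle on the variety of flags. The action of $H$ on this variety is algebraic, hence constructive. By \cite{BZ}, Theorems~6.9 and~6.15, some orbit carries a non-zero equivariant functional. By Frobenius reciprocity, $\mu\xi^{-1}$ is then a product of powers of modulus characters on the stabilizer of a point of this orbit. Such a product is trivial on compact subgroups.
\end{proof}

\subsection{Tori and reflections in the stabilizer of a flag}

We fix a flag which is relevant for $\xi$. We extend it to
\[
0=X_0\subset X_1\subset\dots\subset X_{2t}\subset X_{2t+1}=V,\qquad X_{2t+1-j}=X_j^\perp .
\]
We put $Y=X_1\cap W$ and consider on $Y$ the quadratic form $q(x)=(Jx,x)$. We also put
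\[
R=\{x\in Y;\; Jx\perp X_1\}.
\]
The key step is

\begin{lemma}\label{torus}
For $1\le j\le 2t$ we have $JR\cap X_j\subset X_{j-1}+U$.
\end{lemma}

\begin{proof}
Suppose that $x\in R$ and $Jx\in X_j$, but $Jx\notin X_{j-1}+U$. Then there is a vector $y\in W\cap X_{j-1}^\perp$ with $(Jx,y)=1$. We write $(a\wedge b)(v)=(v,b)a-(v,a)b$ and consider the element
\[
Z=x\wedge Jy+Jx\wedge y
\]
of $\mathfrak{so}(V)$. It kills $U$, and for $v\in W$ both $JZv$ and $ZJv$ are equal to
\[
(v,Jy)Jx-(v,Jx)Jy+\delta(v,y)x-\delta(v,x)y .
\]
So $Z$ lies in the Lie algebra of $H$.

If $a\in X_i$ and $b\perp X_{i-1}$, then $a\wedge b$ preserves the extended flag. It contributes $(a,b)$ to the trace on the $i$-th graded piece and $-(a,b)$ to the trace on the $(2t+2-i)$-th. We apply this to the first summand of $Z$ with $i=1$ and to the second with $i=j$. In particular, $Z$ preserves the flag.

We claim that $y$ can be chosen such that $Z$ is diagonalizable with integral eigenvalues. The vectors $x$ and $Jx$ span a totally isotropic space, since $x\in R$. Assume first that $(x,y)=0$. Then $x$ and $Jx$ are independent, and both are fixed by $Z$. Since $Z$ is skew-adjoint, it also has two independent eigenvectors for $-1$. Since its rank is at most $4$, it is diagonalizable with eigenvalues $0,\pm1$. Now $(x,y)=0$ is automatic for $j\ge2$, and it can be arranged for $j=1$ unless $x$ is an eigenvector of $J$. In that last case we take $y$ in the same eigenspace of $J$ as $x$. Then $Z=2\,Jx\wedge y$ is diagonalizable with eigenvalues $0,\pm2$.

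We obtain a cocharacter $\lambda(z)=z^Z$ of the stabilizer of the flag in $H$. Since $2t+2-j\ge2$, the traces above give
\[
\mu\circ\lambda=\mu_1\mu'\qquad\text{with}\qquad \mu'\in\{1,\mu_1,\mu_2^{\pm1},\dots,\mu_t^{\pm1}\}.
\]
The flag is relevant and $\xi^2=1$, so $(\mu_1\mu')^2$ is trivial on $\calO^\times$. This contradicts Definition~\ref{opposed}.
\end{proof}

\begin{lemma}\label{rank}
The rank of $q$ is at least $b_1-2u$.
\end{lemma}

\begin{proof}
Let $d=\dim X_1/Y$. This is the rank of the pairing between $X_1$ and $U$, so $U\cap X_1^\perp$ has dimension $u-d$. Both $JR$ and $U\cap X_1^\perp$ are filtered by their intersections with $X_1,\dots,X_{2t}$. By Lemma~\ref{torus}, the image of $JR\cap X_j$ in $X_j/X_{j-1}$ is contained in that of $U\cap X_j$. Hence $\dim R\le u-d$.

The form $(Jx,y)$ maps the radical of $q$ to the dual of $X_1/Y$, with kernel $R$. So the radical has dimension at most $u$. Since $\dim Y=b_1-d\ge b_1-u$, the lemma follows.
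\end{proof}

Let $x\in W$ satisfy $(x,x)=0$ and $(Jx,x)\ne0$. Then $x$ and $Jx$ span a $J$-stable hyperbolic plane. We let $r_x\in H$ be $-1$ on this plane and the identity on its orthogonal complement. Over $F'$ it is the reflection in $x$.

\begin{lemma}\label{reflection}
For $x\in Y$ with $q(x)\ne0$ we have $\xi(r_x)=\mu_1(-1)$.
\end{lemma}

\begin{proof}
For $v\perp x$ we have $r_xv=v-2(v,Jx)\,x/q(x)$. Hence $r_x$ preserves the flag, has determinant $-1$ on $X_1$, and acts trivially on $X_1^\perp/X_1$. So $\mu(r_x)=\mu_1(-1)$, and $r_x$ has finite order.
\end{proof}

\subsection{Proof of Theorem~\ref{local}}

Suppose there is a non-zero $H'$-invariant functional on $I$. Then there is a non-zero $(H,\xi)$-equivariant one for some character $\xi$ of $H/H'$. Lemmas~\ref{localization}, \ref{rank} and~\ref{reflection} give a totally isotropic subspace $Y_1\subset W$ on which $q(x)=(Jx,x)$ has rank at least $b_1-2u$, and such that $\xi(r_x)=\mu_1(-1)$ whenever $x\in Y_1$ and $q(x)\ne0$.

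Now interchange $(b_1,\mu_1)$ and $(b_2,\mu_2)$. The resulting induced representation has the same composition factors as $I$. Both are unitary, so they are isomorphic. Our hypotheses are symmetric in the two indices. Hence for the {\it same} $\xi$ we obtain a totally isotropic subspace $Y_2\subset W$ on which $q$ has rank at least $b_2-2u$ and $\xi(r_x)=\mu_2(-1)$.

The two ranks are positive and their sum is at least $5$. A quadratic form in five variables over a $p$-adic field is isotropic, and a non-degenerate isotropic form represents every value. So there are $x_1\in Y_1$ and $x_2\in Y_2$ with $q(x_1)=q(x_2)\ne0$. By \eqref{form} we have $\langle x_1,x_1\rangle=\langle x_2,x_2\rangle$. Thus $r_{x_1}r_{x_2}$ has trivial determinant and spinor norm over $F'$, and it lies in $H'$. We conclude
\[
\mu_1(-1)=\xi(r_{x_1})=\xi(r_{x_2})=\mu_2(-1),
\]
which is a contradiction. \qed

\subsection{The periods over quadratic cycles}

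We return to the global situation.

\begin{proposition}\label{quadratic}
Let $\Pi$ be as in Proposition~\ref{existence}, and let $f\in\Pi_f$. Then $\int_N\alpha_f=0$ for every quadratic geodesic $k$-cycle $N$.
\end{proposition}

\begin{proof}
Otherwise Lemma~\ref{period} gives a non-zero $\tilde H(F_w)$-invariant functional on $\Pi_w$. The quadratic characters of $G_0(F_w)$ are trivial on the image of $\tilde H(F_w)$, which is a perfect group, and $I$ is semisimple. By Proposition~\ref{existence}(ii) we obtain a non-zero $H'$-invariant functional on $I$. We have $u=c-1$, so by \eqref{b} this contradicts Theorem~\ref{local}.
\end{proof}

\section{The special cycles}

\subsection{The theta lift and its Fourier coefficients}

Let $\Pi'$ be an irreducible automorphic representation of $G(\A)$. We write $\Theta_j(\Pi')$ for its theta lift to $\Sp_{2j}$, or to the metaplectic cover if $n$ is even. Here $G(\A)$ acts linearly on $\calS(V(\A)^j)$. We call $\phi\mapsto\int_{[\Orth(U^\perp)]}\phi(h)\,dh$ the {\it $U$-period} on $\Pi'$.

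\begin{lemma}\label{unfold}
We have $\Theta_j(\Pi')\ne0$ if and only if the $U$-period on $\Pi'$ is non-zero for some subspace $U\subset V$ of dimension at most $j$.
\end{lemma}

\begin{proof}
Since $V$ is anisotropic, Witt's theorem shows that the tuples $\mathbf x\in V^j$ with a given Gram matrix form a single $G(F)$-orbit. The stabilizer of $\mathbf x$ is $G_{\mathbf x}=\Orth(U^\perp)$, where $U$ is the span of $\mathbf x$. The corresponding Fourier coefficient of the lift of $\phi$ against the Schwartz function $\varphi$ is
\[
\int_{G_{\mathbf x}(\A)\back G(\A)}\varphi(x^{-1}\mathbf x)\int_{[G_{\mathbf x}]}\phi(hx)\,dh\,dx .
\]
The orbit of $\mathbf x$ in $V(\A)^j$ is closed. So this vanishes for all $\varphi$ and $\phi$ if and only if the $U$-period does.
\end{proof}

\begin{lemma}\label{firstoccurrence}
Let $\Pi$ have degree $k$, and suppose that $\int_N\alpha_f\ne0$ for a special $k$-cycle $N$. Then for some character $\xi$ as in \eqref{xi} we have
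\[
\Theta_{n-k}(\Pi\otimes\xi)\ne0\qquad\text{and}\qquad\Theta_j(\Pi\otimes\xi)=0\quad\text{for } j<n-k .
\]
\end{lemma}

\begin{proof}
Let $V=W\oplus U$ and $\phi$ be as in Lemma~\ref{period}, and put $H=\Orth(W)$. The function $h\mapsto\int_{[\tilde H]}\phi(\tilde hh)\,d\tilde h$ on $H(\A)$ is not zero. It factors through the quotient $Q$ of $H(\A)$ by $H(F)$ and the image of $\tilde H(\A)$. The spinor norms of $\SO(W)(F)$ are all the elements of $F^\times$ which are positive at the definite places, see \cite{OM}, 101:8. Hence $(\det,\sn)$ embeds $Q$ into the compact abelian group
\[
\Bigl(\{\pm1\}\back\prod_v\{\pm1\}\Bigr)\times\Bigl(F^\times\A^{\times2}\back\A^\times\Bigr).
\]
By Fourier expansion on $Q$ we find $\xi$ with $\int_{[H]}\phi\,\xi\ne0$. Lemma~\ref{unfold} gives $\Theta_{n-k}(\Pi\otimes\xi)\ne0$.

A reflection in a positive vector of $W_{v_0}$ which fixes the base point sends $e$ to $-e$, and hence $\phi$ to $-\phi$. Therefore $\xi_{v_0}$ is $-1$ on the reflections in positive vectors.

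Now suppose that the $U'$-period on $\Pi\otimes\xi$ is non-zero for some $U'$ of dimension less than $n-k$. Since $\Pi_{v_0}$ is irreducible, there is $f'\in\Pi_f$ such that
\[
\beta(x)=\int_{[\Orth(U'^\perp)]}\xi(h)\,\alpha_{f'}(hx)\,dh
\]
is a non-zero closed $k$-form on $D$. The space $U'^\perp_{v_0}$ contains a positive subspace of dimension $k+1$, and $\beta$ transforms by the determinant under its orthogonal group $\Orth(k+1)$. The general orbit of this group in $D$ is a $k$-sphere. The stabilizer of a point on it acts on the tangent space of $D$ by the standard representation of $\Orth(k)$ plus a trivial one. So along the sphere $\beta$ has only a tangential component, and this is a constant multiple of the volume form. The sphere bounds, so the constant is zero. Hence $\beta=0$, a contradiction. Lemma~\ref{unfold} completes the proof.
\end{proof}

\subsection{The standard $L$-function}

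We let $L(s,\Pi')$ be the complete standard $L$-function, with the local factors of Lapid-Rallis \cite{LR}. For the Langlands quotient of $\delta_1\times\dots\times\delta_r\rtimes\sigma$, with $\delta_i$ essentially square integrable and $\sigma$ tempered, the local factor is
\begin{equation}\label{localfactor}
L(s,\sigma)\prod_iL(s,\delta_i)L(s,\delta_i^\vee),
\end{equation}
and $L(s,\sigma)$ is holomorphic for $\operatorname{Re}(s)\ge1/2$, see \cite{LR,Y}. The Rallis inner product formula has the following consequence.

\begin{theorem}[\cite{Y}; \cite{GQT}, Theorem~1.3]\label{rallis}
Let $n<2j\le2n$. If $\Theta_j(\Pi')\ne0$ and $\Theta_i(\Pi')=0$ for $i<j$, then $\Theta_j(\Pi')$ is cuspidal, and $L(s,\Pi')$ is holomorphic and non-zero at $s=j-(n-1)/2$.
\end{theorem}

For $j=n-k$ this is the point $s_0$.

\begin{proposition}\label{special}
Let $\Pi$ be as in Proposition~\ref{existence}, and let $f\in\Pi_f$. Then $\int_N\alpha_f=0$ for every special $k$-cycle $N$.
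\end{proposition}

\begin{proof}
Suppose not, and let $\Pi'=\Pi\otimes\xi$ be as in Lemma~\ref{firstoccurrence}. Its Satake parameters are those of $\psi\otimes\eta$ for some quadratic $\eta$. By Theorem~\ref{rallis}, the lift $\Theta_{n-k}(\Pi')$ is cuspidal and $L(s_0,\Pi')\ne0$.

By the unramified theta correspondence \cite{K}, the Satake parameters of the lift are, up to a quadratic twist, those of $(\psi\otimes\eta)\boxplus1[c]$. The parameter of a discrete automorphic representation of the symplectic or metaplectic group has no repeated summand (\cite{A}, Theorem~1.5.2; \cite{GI}, Theorem~1.1), and it is determined by the Satake parameters \cite{JS}. Hence $\psi\otimes\eta$ does not contain $1[c]$. That is, $\eta\ne1$, and $\chi'\eta\ne1$ if $c=1$.

For a large finite set $S$ of places we have
\[
L^S(s,\Pi')=\prod_{j=0}^{c-1}L^S\Bigl(s+\frac{c-1}2-j,\eta\Bigr)\prod_{i=1}^t\prod_{j=0}^{b_i-1}L^S\Bigl(s+\frac{b_i-1}2-j,\tau_i\otimes\eta\Bigr),
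\]
times $L^S(s,\chi'\eta)$ if $n$ is odd. By what we have just seen, every factor is holomorphic at $s_0$. For $i=1,2$, the number $j=(c+b_i-1)/2$ is an integer between $0$ and $b_i-1$, by \eqref{b}. The corresponding factor at $s_0$ is $L^S(\frac12,\tau_i\otimes\eta)$. So $L^S(s_0,\Pi')=0$ by Lemma~\ref{rootnumber}.

It remains to see that no local factor at $v\in S$ has a pole at $s_0\geq 1$. For finite $v$, a pole of \eqref{localfactor} at $s_0$ would require one of the characters $|\cdot|^{\pm s_0}$ in the cuspidal support of some $\delta_i$. This is excluded by Proposition~\ref{existence}(iii). At a definite place $\Pi'_v$ is tempered. At $v_0$ it is tempered if $c=1$. If $c>1$, it is a Langlands quotient with $r=1$ and with $\delta_1$ a character of absolute value $|\cdot|^{(c-1)/2}$, see \cite{BW}, VI.4. The factor is then holomorphic for $\operatorname{Re}(s)>(c-1)/2$. We conclude that $L(s_0,\Pi')=0$, a contradiction.
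\end{proof}

\subsection{Main result}

We now combine the two kinds of cycles.

\begin{theorem}\label{main}
Let $(4n+2)/9\le k<n/2$. There are a congruence quotient $M=\G\back D$ and a non-zero harmonic $k$-form on $M$ whose integral over every geodesic $k$-cycle is zero. For every finite cover $M'$ of $M$, the geodesic $k$-cycles span a proper subspace of $H_k(M',\Q)$.
\end{theorem}

\begin{proof}
Take $\Pi$ from Proposition~\ref{existence}, and choose $f$ and $\G$ as in Section~\ref{harmonic} such that $\alpha_f\ne0$ on $M$. By Lemma~\ref{classification}, every geodesic $k$-cycle is quadratic or special. So the first claim follows from Propositions~\ref{quadratic} and~\ref{special}. The pullback of $\alpha_f$ to $M'$ is a non-zero harmonic form, and a geodesic cycle in $M'$ is also one in $M$. This gives a non-zero class in $H^k(M',\C)$ which vanishes on all geodesic $k$-cycles.
\end{proof}

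\section{The existence of $\Pi$}\label{traceformula}

In this section we prove Proposition~\ref{existence}. For odd $n$, representations of $G_0(F_v)$ are taken up to conjugation by $G(F_v)$, and test functions are taken to be invariant under the corresponding outer automorphism, as in \cite{A}.

\subsection{The endoscopic expansion}

We let $\calS_\psi$ and $\calS_{\psi_v}$ be the component groups of the centralizers of $\psi$ and $\psi_v$, modulo the center of the dual group. An element $s$ determines an endoscopic group of $G_0$ and a stable character on it. We write $\Phi_v(\psi_v,s)$ for the value of this stable character on the transfer of a test function $\Phi_v$. Up to a non-zero constant, this distribution only depends on the image of $s$ in $\calS_{\psi_v}$.

The stabilized trace formula and the stable multiplicity formula (\cite{A}, Theorem~4.1.2) give the following. For our inner forms it is derived in \cite{MR}, \S2.3, following \cite{T}, \S4. It applies since $\psi$ is discrete and, for odd $n$, has a summand of odd dimension.

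\begin{theorem}\label{expansion}
Let $S$ be a sufficiently large finite set of places, and let $\Phi=\otimes_{v\in S}\Phi_v$. The trace of $\Phi$ on the part of $L^2([G_0])$ which is unramified outside $S$ with the Satake parameters of $\psi$ is equal to
\[
\sum_{s\in\calS_\psi}C_s\prod_{v\in S}\Phi_v(\psi_v,s)
\]
with non-zero constants $C_s$.
\end{theorem}

\subsection{The local packets}\label{packets}

\subsubsection{The real places}

By the choice of the $\kappa_i$, the summands $\tau_i[b_i]$ contribute consecutive segments to the infinitesimal character of $\psi_v$. Together these fill out $\pm\frac{c+1}2,\dots,\pm\frac{n-1}2$. So $\psi_v$ has the infinitesimal character of the trivial representation, and it is a parameter of Adams-Johnson type. By \cite{AJ,AMR}, the distribution $\Phi_v(\psi_v,1)$ is a non-zero combination of characters of cohomologically induced representations. At $v_0$ the inducing subgroup is
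\[
\Uni(b_1)\times\dots\times\Uni(b_t)\times\SO(c,1),
\]
so on $\SO_0(n,1)$ these representations agree with $\pi_k$. At a definite place we obtain the trivial representation.

\subsubsection{The finite places}

Since the $\tau_i$ are dihedral, $\psi_v$ is trivial on the $\SL_2$ of the Weil-Deligne group. Interchanging the two copies of $\SL_2$ gives a tempered parameter $\hat\psi_v$. We use the following facts, for which see \cite{A,AGIKMS,X} in the quasi-split case and \cite{MR}, \S\S3--4, in general.

\begin{enumerate}
\item[(a)] The $L$-packet of $\hat\psi_v$ for $G_0(F_v)$ is non-empty if $G_0$ is quasi-split at $v$, or if the central element $-1$ does not lie in the identity component of the centralizer of $\psi_v$.
\item[(b)] If this packet is non-empty, the distributions $\Phi_v(\psi_v,s)$, $s\in\calS_{\psi_v}$, form a basis of the span of the characters of the Aubert duals of its members.
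\item[(c)] A character of $\GL_1$ in the cuspidal support of a member of this packet has the form $\rho|\cdot|^x$, where $\rho[a]$ is a summand of $\psi_v$ and $x\in\{\frac{a-1}2,\frac{a-3}2,\dots,\frac{1-a}2\}$.
\end{enumerate}

The condition in (a) holds at every finite place. Indeed, outside $\Sigma$ the group is quasi-split. For $v\in\Sigma$, the parameter $\psi_v$ has an irreducible self-dual summand of multiplicity one, namely $1[c]$ for even $n$ and $\tau_{1,v}[b_1]$ for odd $n$. The centralizer acts on this summand through $\pm1$, so $-1$ does not lie in its identity component.

At $w$, the parameter factors through the Levi subgroup of $P$, and there it is the parameter of the character \eqref{mu}. Hence $\Phi_w(\psi_w,1)$ is a non-zero multiple of the character of $I$.

\subsection{Proof of Proposition~\ref{existence}}

We choose $v_1\in\Sigma$, with $\chi'_{v_1}\ne1$ if $n$ is odd. This is possible by the choice of $\Sigma$, since $\omega_v\neq1$ for $v\in\Sigma$. The summands of $\psi$ remain irreducible and distinct at $v_1$, so $\calS_\psi\to\calS_{\psi_{v_1}}$ is injective. By (b) there is a test function $\Phi_{v_1}$ with $\Phi_{v_1}(\psi_{v_1},1)=1$ and $\Phi_{v_1}(\psi_{v_1},s)=0$ for all $s\ne1$ in $\calS_\psi$. For this function the trace in Theorem~\ref{expansion} is
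\[
C_1\prod_{v\in S,\ v\ne v_1}\Phi_v(\psi_v,1).
\]
Here we take $S$ to contain $w$, $\Sigma$ and the real places. By Section~\ref{packets} no factor vanishes identically. By the linear independence of characters, there is an irreducible automorphic representation $\pi$ of $G_0(\A)$, with the Satake parameters of $\psi$ outside $S$, such that $\pi_v$ occurs in $\Phi_v(\psi_v,1)$ for all $v\in S$ other than $v_1$. Theorem~\ref{expansion} for general $\Phi$ shows that $\pi_{v_1}$ is one of the representations in (b).

Aubert duality preserves the cuspidal support. So (c) applies to $\pi_v$ for the finite places in $S$, and outside $S$ it can be read off from the Satake parameter. The summands of $\psi_v$ are unitary. The exponents $x$ which arise from $\tau_1[b_1]$ and $\tau_2[b_2]$ lie in $\frac c2+\Z$, by \eqref{b}. Those which arise from the other summands satisfy $|x|\le\frac{c-1}2$. None of them equals $\pm s_0=\pm\frac{c+1}2$.

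Finally, we choose an irreducible automorphic representation $\Pi_0$ of $G(\A)$ whose restriction to $[G_0]$ is not orthogonal to $\pi$. For each $v$, the restriction of $\Pi_{0,v}$ to $G_0(F_v)$ consists of $\pi_v$ and possibly its conjugate under $G(F_v)$. Since $I$ is isomorphic to its conjugate, $\Pi_0$ has the properties (i), (ii) and (iii). Its components at the real places are twists of $\pi_k$ and of the trivial representation by characters. Hence $\Pi=\Pi_0\otimes\xi$ has degree $k$ for a suitable character \eqref{xi}. This completes the proof of Proposition~\ref{existence}, and with it the proof of Theorem~\ref{main}. \qed

\end{document}
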